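\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{paralist}
\usepackage{hyperref}

\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\kl}{kl}
\DeclareMathOperator{\Poi}{Poi}
\DeclareMathOperator{\Var}{Var}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}
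\title[Sparse Random Geometric Graphs below the Detection Threshold]
{Sparse Random Geometric Graphs below the Detection Threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We identify the law of the sparse random geometric graph on the sphere $S^{d-1}$ in dimensions where it differs from the Erd\H{o}s--R\'enyi graph. In the first part, the average degree $c$ is bounded below and at most a small power of the number $n$ of vertices. We show that for $d\geq K(1+c)^2\log n$, the graph is close in total variation to an Erd\H{o}s--R\'enyi graph to which short cycles have been added independently. For fixed $c$, the order $\log n$ is optimal. In the second part, we reduce testing problems for these graphs to testing problems for Poisson variables. This gives the limiting total variation distance at the detection threshold and a sequence of further thresholds $d\asymp(c\log n)^{k/(k-2)}$. It also gives the sharp threshold, at fixed average degree, in the dimension estimation problem of Bubeck, Ding, Eldan and R\'acz: exact recovery of $d$ breaks down at $\frac29(\log n)^3/(\log\log n)^2$.
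\end{abstract}
\keywords{random geometric graphs, correlated edges, planted cycles, dimension estimation}
\subjclass[2020]{05C80, 60D05, 62B15}
\maketitle

\section{Introduction}

The random geometric graph $G(n,p,d)$ is built from $n$ independent uniform points on the unit sphere of $\mathbb{R}^d$. Two points are joined if their inner product exceeds a threshold, chosen so that each edge has probability $p$. The edges are correlated, and the correlations fade as $d$ grows. The authors of \cite{BDER} asked when this graph can be told apart from the Erd\H{o}s--R\'enyi graph $G(n,p)$, and when $d$ can be read off from it. For $p=1/2$ the thresholds are $d\asymp n^3$ resp.\ $d\asymp n$. For $p=c/n$ they showed that triangles detect the geometry if $d\ll\log^3n$, and conjectured that this is optimal. We study the sparse graph at and below this dimension. There, $G(n,p)$ is no longer a valid approximation, and to our knowledge no other description of the law in total variation has been available. In particular, the optimal testing error at the threshold and the limits of dimension estimation were open for sparse graphs.

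We briefly review earlier work. The high-dimensional model was first studied in \cite{DGLU}. For $p=c/n$, it was shown to be indistinguishable from $G(n,p)$ for $d\geq n^{3/2}\operatorname{polylog}n$ in \cite{BBN}, and for $d\gtrsim\log^{36}n$ in \cite{LMSY}. The conjectured general threshold $d\asymp(np\log(1/p))^3$ was confirmed for $p\geq n^{-1/5}\operatorname{polylog}n$ in \cite{HMS}, for $p\gtrsim n^{-2/3}/\log n$ in \cite{DMSWX1}, and for all polynomially growing degrees in \cite{DMSWX2}. At the threshold itself, the limiting total variation distance is known for Wishart matrices \cite{RR} and for graphs with fixed $p$ \cite{MW}. Below the threshold, \cite{LMSY} and \cite{BB} enclose $G(n,p,d)$ between two Erd\H{o}s--R\'enyi graphs of slightly different densities. For Wishart matrices, a sequence of phase transitions below $d\asymp n^3$ was found in \cite{CW}. Likelihood ratios that depend only on short cycles are familiar from small subgraph conditioning \cite{RW,MNS}. That method compares contiguous models, whereas in most of our range the two models are asymptotically singular.

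The material is arranged in two parts. Section~\ref{sec:law} contains Theorem~\ref{thm:law}, which states that $G(n,p,d)$ is asymptotically an Erd\H{o}s--R\'enyi graph with independently planted short cycles. At fixed average degree this holds down to $d\geq K'\log n$ for a constant $K'$. Part of the proof resembles the work of Catalano, Fleermann and Kirsch \cite{CFK} on matrices with correlated entries. They sort a sum over walks by profile, control each summand by a moment whose order is chosen for that summand, and pay for overlaps between walks with lost free vertices. We use a similar splitting for the conditional probability of an edge, revealing the edges one at a time as in \cite{BBN}. The sum over paths that we need is produced by reflecting a cluster of points. This device is due to Wolff \cite{Wolff}; see \cite{CP} for rigorous applications and \cite{BM} for the related method of disagreement percolation. Section~\ref{sec:testing} contains Theorem~\ref{thm:poisson}, which reduces the planted models to independent Poisson variables. From it we derive graph analogues of the transitions in \cite{CW}, sparse counterparts of the limit in \cite{MW}, and the threshold for recovering the dimension.

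\section{Geometric graphs and planted cycles}
\label{sec:law}
\subsection{Setup and Results}
We identify a graph on $[n]:=\{1,\ldots,n\}$ with its edge set, so $|H|$ is the number of edges of $H$. Paths and cycles do not repeat vertices. Let $x_1,\ldots,x_n$ be independent with the uniform law $\sigma$ on $S^{d-1}$. Choose $\tau$ with $\Prob(\ip{x_1}{x_2}\geq\tau)=p$, and set
\[
a(x,y):=\one\{\ip xy\geq\tau\},\qquad G:=\{\{i,j\}\,|\,i\neq j,\ a(x_i,x_j)=1\}.
\]
We denote the law of $G$ by $P_d$ and the law of $G(n,p)$ by $Q$. We abbreviate
\[
c:=np,\qquad L:=\log n,\qquad \eta:=\sqrt{L/d},\qquad R:=\Big\lfloor\frac{L}{4\log(2+c)}\Big\rfloor .
\]
Both $c$ and $d$ may depend on $n$. Our conditions are
\begin{align}
c_0\ \leq\ c\ &\leq\ n^{\eps},\label{eq:A1}\tag{A1}\\
d\ &\geq\ K(1+c)^2\log n.\label{eq:A2}\tag{A2}
\end{align}
Here $c_0>0$ is arbitrary but fixed, $\eps>0$ is a sufficiently small absolute constant, and $K$ is sufficiently large in terms of $\eps$. Throughout, $n$ is large in terms of $c_0$, $\eps$ and $K$. The letter $C$ and the symbol $O(\cdot)$ refer to absolute constants, which do not depend on $\eps$ or $K$.

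Removing leaves one by one shows that $\Prob(F\subseteq G)=p^{|F|}$ for every forest $F$. For a cycle $\gamma$ of length $k\geq3$ we define $w_k=w_k(d)$ by
\[
\Prob(\gamma\subseteq G)=w_k\,p^k .
\]
The following bounds are proved in Appendix~\ref{app:weights}.

\begin{lemma}
\label{lem:weights}
Under \eqref{eq:A1} and \eqref{eq:A2} we have for all $k\geq3$:
\[
1+\tfrac12L\eta^{k-2}\ \leq\ w_k\ \leq\ \exp\big(L(C\eta)^{k-2}\big)\ \leq\ n^\eps .
\]
\end{lemma}

\begin{definition}
\label{def:planted}
A cycle is \emph{short} if its length is at most $R$. A \emph{weight sequence} is a vector $\omega=(\omega_3,\ldots,\omega_R)$ with entries in $[1,n^\eps]$. Given $\omega$, we sample $G(n,p)$ and then add each short cycle $\gamma$ of the complete graph on $[n]$ independently with probability
\[
\theta_\gamma:=(\omega_{|\gamma|}-1)\,p^{|\gamma|}.
\]
The added cycles are called \emph{planted}, and the law of the resulting graph is denoted by $Q_\omega$.
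\end{definition}

By Lemma~\ref{lem:weights}, $w=w(d):=(w_3,\ldots,w_R)$ is a weight sequence. For this choice, $\theta_\gamma$ is the amount by which $\gamma$ is more likely to appear in $G$ than in $G(n,p)$. Our first main result says that these excess probabilities account for the entire difference between the two models.

\begin{theorem}
\label{thm:law}
There are absolute constants $\eps,K>0$ with the following property. If $c_0>0$, $n\geq n_0(c_0)$, and \eqref{eq:A1} and \eqref{eq:A2} hold, then
\[
\TV\big(P_d,Q_{w(d)}\big)\ \leq\ n^{-1/10}.
\]
\end{theorem}

\begin{remark}
For fixed $c$, condition \eqref{eq:A2} has the optimal order, see Section~\ref{sec:lowdim}. For growing $c$ we do not claim that the factor $(1+c)^2$ is optimal, and degrees above $n^\eps$ are not covered.
\end{remark}

\subsection{Examples}
\subsubsection{Lipschitz graph parameters.}
\begin{corollary}
Under \eqref{eq:A1} and \eqref{eq:A2}, the two models can be coupled so that with probability tending to one, $G$ contains $G(n,p)$ and has at most $n^{1/3}$ further edges.
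\end{corollary}
\begin{proof}
The expected number of planted edges is at most $n^\eps\sum_{k\leq R}c^k\leq Rn^{1/4+\eps}$. Now use Markov's inequality and Theorem~\ref{thm:law}.
\end{proof}
Thus a parameter which changes by a bounded amount when an edge is added has the same limit theorems on the scale $\sqrt n$ in both models. Examples are the independence number, the matching number and the size of a maximum cut.

\subsubsection{Failure in lower dimensions.}
\label{sec:lowdim}
Let $c$ be fixed and $2\leq d\leq L/10$. Halving the angular radius of a cap reduces its measure by a factor of at most $2^{d}$. Hence $w_3p^3\geq(2^{-d}p)^2$, so $w_3\geq n^{0.85}$. Planting the triangles alone would add more than $n^{3/4}$ edges to $G(n,p)$ with probability tending to one. But the edges of $G$ are pairwise independent, so $|G|$ has the same mean and variance as in $G(n,p)$. The conclusion of Theorem~\ref{thm:law} therefore fails.

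\subsection{Proof of Theorem~\ref{thm:law}}
We write $X\preceq Y$ if $X\leq n^{C\eps}Y$. Only finitely many such constants $C$ occur, and $\eps$ is fixed after all of them. Powers of $L$ and of $1+c$ with bounded exponent are $\preceq1$. With $\rho:=\mathrm e^{-10}p/(1+c)$ we have
\begin{equation}
\label{eq:sizes}
\frac1n\preceq\rho\leq p\preceq\frac1n,\qquad n\rho\leq \mathrm e^{-10},\qquad n^{1/4}\preceq(2+c)^R\leq n^{1/4},\qquad 4\leq R\leq \frac L2 .
\end{equation}
A family of points is \emph{separated} if any two of them satisfy $|\ip xy|\leq\eps$. The estimates on spherical caps that we need are collected in Lemma~\ref{lem:caps}.

Fix an order of the pairs of vertices, and let $\Ocal_e$ be the set of pairs preceding $e=\{u,v\}$. For a graph $H$ set
\[
\hat w_e(H):=\begin{cases}w_{\ell+1}&\text{if $u$ and $v$ have distance $\ell<R$ in $H\cap\Ocal_e$,}\\ 1&\text{otherwise.}\end{cases}
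\]
Let $\hat P$ be the law of the graph obtained by going through the pairs in order and including $e$ with probability $p\hat w_e$. We will show
\begin{align}
\KL(P_d\,\|\,\hat P)\ &\preceq\ n^{-1/4},\label{eq:goal1}\\
\TV(\hat P,Q_w)\ &\preceq\ n^{-1/4}.\label{eq:goal2}
\end{align}
By Pinsker's inequality these give $\TV(P_d,Q_w)\preceq n^{-1/8}$, which proves the theorem.

For \eqref{eq:goal1} we bound the error in the conditional probability of $e$ by three summands,
\begin{equation}
\label{eq:decomposition}
\big|p^{-1}\Prob(e\in G\,|\,G\cap\Ocal_e)-\hat w_e(G)\big|\ \leq\ Y_1+Y_2+n^{C\eps}D .
\end{equation}
As in \cite{CFK}, the summands are treated separately, so that no mixed terms arise. For $Y_1$ and $Y_2$ we use first moments. The first moment of $D$ is too large, and we use a truncated second moment instead. All overlaps between paths or cycles are handled by the next lemma.

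\begin{lemma}
\label{lem:overlap}
Let $J$ be a graph on a set $W$ of at most $2L$ vertices whose cycle space has dimension at most two. Let $\gamma$ range over the cycles which meet $W$ and are not contained in $J$. Then
\[
\sum_{|\gamma|\leq R}p^{|\gamma\setminus J|}\preceq n^{-3/4}\qquad\text{and}\qquad\sum_{|\gamma|\leq L+1}(2\rho)^{|\gamma\setminus J|}\preceq n^{-1}.
\]
\end{lemma}
\begin{proof}
Let $(q,\ell_0)$ be $(p,R)$ resp.\ $(2\rho,L+1)$. Cut $\gamma$ at its vertices in $W$. Each piece is an edge of $J$ or an \emph{excursion}, which has its ends in $W$, its interior outside $W$, and no edge in $J$. There are $m\geq1$ excursions, and between consecutive ones $\gamma$ follows a possibly trivial path in $J$. Two vertices are joined by at most four paths in $J$, since two such paths differ by an element of the cycle space. There are at most $|W|^2n^{\ell-1}$ oriented excursions of length $\ell$. Thus the sum is at most $\sum_{m\geq1}\zeta^m$, where $\zeta:=4|W|^2\sum_{1\leq\ell\leq\ell_0}n^{\ell-1}q^\ell$. By \eqref{eq:sizes}, $\zeta\preceq n^{-3/4}$ resp.\ $\zeta\preceq n^{-1}$.
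\end{proof}

\subsubsection{Reflections.}
Let $r$ be the reflection in the hyperplane orthogonal to a unit vector $\nu$. We say that $x$ and $y$ form a \emph{bond} if
\[
b(x,y):=|a(x,y)-a(rx,y)|
\]
equals one. Since $\ip{rx}y=\ip x{ry}$, the function $b$ is symmetric and does not change when either argument is reflected.

\begin{lemma}
\label{lem:reflection}
Let $\Ocal$ be a set of pairs and $u\in W\subseteq[n]$. Fix the points $(x_i)_{i\in W}$, the other points being independent and uniform. Let $\Bcal$ be the event that a path of bonds in $\Ocal$ leads from $u$ to $W\setminus\{u\}$. Then for every graph $H$, the probability $\Prob(G\cap\Ocal=H,\ \Bcal^c)$ does not change if $x_u$ is replaced by $rx_u$.
\end{lemma}
\begin{proof}
Fix $A\subseteq[n]$ with $A\cap W=\{u\}$, and consider the event that $A$ is the component of $u$ in the graph of bonds in $\Ocal$. Reflect all $x_i$ with $i\in A$. This replaces $x_u$ by $rx_u$ and preserves the law of the points outside $W$. It preserves all bonds, hence the event. It also preserves $G\cap\Ocal$: inner products within $A$ and within its complement do not change, and pairs of $\Ocal$ between the two sets are not bonds. Now sum over $A$.
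\end{proof}

\begin{lemma}
\label{lem:bonds}
Let $y_0$ be fixed and $y_1,\ldots,y_m$ independent and uniform. Then the probability that $b(y_{i-1},y_i)=1$ for all $i\in[m]$ is $\preceq\rho^m$, uniformly in $m$, $y_0$ and $r$.
\end{lemma}
\begin{proof}
Let $x\in S^{d-1}$ and $s:=|\ip x\nu|$. We first show
\begin{equation}
\label{eq:drift}
\int b(x,y)\big(1+\sqrt d\,|\ip y\nu|\big)\,\sigma(\mathrm dy)\ \leq\ Cps\sqrt L .
\end{equation}
The integrand is invariant under $y\mapsto ry$, so it suffices to integrate over $B:=\{y\,|\,a(x,y)=1,\ a(x,ry)=0\}$. Write $y=Ux+\sqrt{1-U^2}\,y'$, where $y'$ is uniform on the unit sphere of $x^\perp$ and independent of $U$. Put $Z:=|\ip{y'}\nu|$, so that $\E Z^2\leq1/(d-1)$. On $B$ we have
\[
\tau\leq U<\tau+2s|\ip y\nu|\qquad\text{and}\qquad|\ip y\nu|\leq sU+Z .
\]
If $s\sqrt L\geq1$, we enlarge $B$ to $\{U\geq\tau\}$. By Lemma~\ref{lem:caps} b), the integral is then at most $p(1+\sqrt d\,(Cs\eta+\E Z))\leq Cps\sqrt L$.

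If $s\sqrt L<1$, then $s\leq1/2$ and $s\tau\leq2/\sqrt d$. From $(1-2s^2)U<\tau+2sZ$ we obtain on $B$ that
\[
0\leq U-\tau\leq4s^2\tau+4sZ\leq\frac{8s}{\sqrt d}(1+\sqrt dZ)\qquad\text{and}\qquad 1+\sqrt d\,|\ip y\nu|\leq5(1+\sqrt dZ).
\]
By Lemma~\ref{lem:caps} a), the density of $U$ is at most $Cp\sqrt{dL}$ on $[\tau,1]$. Integrating first over $U$ and then over $Z$ completes the proof of \eqref{eq:drift}.

Now let $V(x):=1+(1+c)\sqrt{KL}\,|\ip x\nu|$. By \eqref{eq:A2} and \eqref{eq:drift},
\[
\int b(x,y)V(y)\,\sigma(\mathrm dy)\leq\frac{Cp}{(1+c)\sqrt K}\,V(x)\leq\rho V(x).
\]
Iterating this and using $1\leq V\preceq1$ proves the lemma.
\end{proof}

In particular, in the setting of Lemma~\ref{lem:reflection}, a union bound over the first $\lfloor L\rfloor$ steps gives
\begin{equation}
\label{eq:long}
\Prob\left(\begin{array}{c}\text{some path of bonds from $u$ with interior}\\ \text{outside $W$ has length greater than $L$}\end{array}\right)\ \preceq\ (n\rho)^{\lfloor L\rfloor}\ \preceq\ n^{-10}.
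\end{equation}

Next we prescribe both ends of the path. A separated family $(y_i)_i$ is \emph{$r$-separated} if also $|\ip{ry_i}{y_j}|\leq\eps$ for all $i\neq j$. A sequence $y_0,\ldots,y_\ell$ is \emph{clean} if it is separated and $a(y_i,y_j)=0$ whenever $|i-j|\geq2$ and $\{i,j\}\neq\{0,\ell\}$.

\begin{lemma}
\label{lem:paths}
Let $2\leq\ell\leq L$, let $y_0,y_\ell$ be fixed, and let $y_1,\ldots,y_{\ell-1}$ be independent and uniform. Let $E$ be the event that all consecutive points are adjacent resp.\ form bonds, and put $q:=p$ resp.\ $q:=\rho$. Then $\Prob(E)\preceq q^{\ell-1}$. If $y_0,y_\ell$ are separated resp.\ $r$-separated, then
\[
\Prob(E)\preceq q^\ell\qquad\text{and}\qquad\Prob(E,\ \text{the sequence is not clean})\preceq q^\ell/n .
\]
\end{lemma}
\begin{proof}
In the case of adjacency we let $r$ be the identity. We call the conditions on consecutive points \emph{links}, and reveal $y_1,\ldots,y_{\ell-1}$ in this order. By Lemma~\ref{lem:bonds}, the conditional probability that each of the next $m$ points is linked to its predecessor is $\preceq q^m$. This gives the first statement.

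Let $\Scal$ be the event that the whole sequence is $r$-separated. If $\Scal$ fails, then some $y_j$ with $0<j<\ell$ violates the condition together with a point known before it. Given the past, this has probability $\preceq n^{-50}$ by Lemma~\ref{lem:caps} c). Ignoring the link from $y_{j-1}$ to $y_j$ and the last link, we find $\Prob(E\setminus\Scal)\preceq q^{\ell-2}n^{-50}\preceq q^\ell/n$.

A point linked to $y_i$ is adjacent to $y_i$ or to $ry_i$. So by Lemma~\ref{lem:caps} d), if the known points are $r$-separated, the next point is linked or adjacent to $m\in\{2,3\}$ prescribed ones among them with probability $\preceq n^{-m}\preceq q^m$. Applied to $y_{\ell-1}$, this gives $\Prob(E\cap\Scal)\preceq q^{\ell-2}q^2$.

Finally, require in addition that $a(y_i,y_j)=1$ for one pair as in the definition of a clean sequence, where $y_j$ is the point revealed later. If $j=\ell-1$, this point is subject to three conditions, which gives $q^{\ell-2}n^{-3}$. Otherwise $y_j$ and $y_{\ell-1}$ are subject to two conditions each, and the other $\ell-3$ random points form at most two runs, which gives $q^{\ell-3}n^{-4}$. Both bounds are $\preceq q^\ell/n$, and there are at most $L^2$ pairs.
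\end{proof}

For a graph $H$ and $W\subseteq[n]$, let $H[W]$ be the set of edges of $H$ inside $W$, and let $H^W:=H\setminus H[W]$. The next lemma shows that $G^W$ hardly depends on the points in $W$.

\begin{lemma}
\label{lem:decouple}
Let $|W|\leq L+1$. Replace $(x_i)_{i\in W}$ by a random family $z$ and call the resulting graph $\tilde G$. Let $E$ be an event such that $(z,\one_E)$ is independent of $(x_i)_{i\notin W}$. Then
\[
\sum_H\big|\Prob(E,\ \tilde G^W=H)-\Prob(E)\,\Prob(G^W=H)\big|\ \preceq\ \frac{\Prob(E)}n+\Prob(E,\ z\text{ is not separated}).
\]
\end{lemma}
\begin{proof}
By conditioning, it suffices to treat a deterministic separated family $z$ and the sure event $E$. Let $z'$ be a family of independent uniform points indexed by $W$. With probability at least $1-n^{-40}$, the union of $z$ and $z'$ is separated. Fix such a $z'$ and pass from $z$ to $z'$ one point at a time.

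When $z_u$ is changed, let $r$ be the reflection with $rz_u=z_u'$. Then $z_u$ and any other current point of $W$ are $r$-separated. Apply Lemma~\ref{lem:reflection}, with $\Ocal$ the set of pairs not contained in $W$. It shows that the law of $\tilde G^W$ changes by at most $\Prob(\Bcal)$ in total variation. On $\Bcal$ there is a path of bonds of length at least two from $u$ to another vertex of $W$, with interior outside $W$. By Lemma~\ref{lem:paths} and \eqref{eq:long},
\[
\Prob(\Bcal)\preceq|W|\sum_{2\leq\ell\leq L}n^{\ell-1}\rho^\ell+n^{-10}\preceq\frac1n .
\]
Sum over the $|W|$ steps and average over $z'$.
\end{proof}

\subsubsection{The conditional probability of an edge.}
We now prove \eqref{eq:goal1}. Fix $e=\{u,v\}$ and write $\Ocal:=\Ocal_e$. Let $\mu_0$ be the law of $G\cap\Ocal$, and $\mu_1$ its conditional law given $e\in G$. Then
\[
\Prob(e\in G\,|\,G\cap\Ocal=H)=p\,\mu_1(H)/\mu_0(H).
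\]
To realize both laws on one space, put $x_u^0:=x_u$. Given all points, let $x_u^1$ be uniform on the cap $\{x\,|\,a(x,x_v)=1\}$. For $i\in\{0,1\}$, let $G_i\subseteq\Ocal$ be the graph obtained by placing $u$ at $x_u^i$, so that $G_i$ has law $\mu_i$. We denote the law of $G_0^W$ by $\mu^W$. Lemma~\ref{lem:decouple} remains valid when all graphs are intersected with $\Ocal$.

Bonds now refer to the reflection $r$ which exchanges $x_u^0$ and $x_u^1$. They are the same for both positions of $u$. By Lemma~\ref{lem:caps} c), $x_u^i$ and $x_v$ are $r$-separated with probability at least $1-n^{-40}$. In view of the first statement of Lemma~\ref{lem:paths}, its other two bounds therefore remain valid for these random endpoints. Below, $\pi$ denotes a path from $u$ to $v$ in $\Ocal$, with length $\ell\in[2,L]$ and vertex set $W$. There are at most $n^{\ell-1}$ such paths of length $\ell$.

\medskip
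\noindent\underline{Case 1: $u$ and $v$ have distance less than $R$ in $H$.}\newline
Let $\ell<R$. We have $\Prob(\pi\subseteq G_0)=p^\ell$ and $\Prob(\pi\subseteq G_1)=w_{\ell+1}p^\ell$. By Lemma~\ref{lem:paths}, these probabilities change by $\preceq p^\ell/n$ if we pass to the events $\{G_i[W]=\pi\}$. We apply Lemma~\ref{lem:decouple} to the latter events, and bound its last term by Lemma~\ref{lem:paths}. This yields
\[
\sum_{H:\,H[W]=\pi}\Big(|\mu_0(H)-p^\ell\mu^W(H^W)|+|\mu_1(H)-w_{\ell+1}p^\ell\mu^W(H^W)|\Big)\preceq\frac{p^\ell}n .
\]
Since $w_{\ell+1}\preceq1$, the same bound holds for the sum of $|\mu_1(H)-w_{\ell+1}\mu_0(H)|$. Every $H$ in Case~1 satisfies $H[W]=\pi$ for a shortest path $\pi$ from $u$ to $v$, and then $\hat w_e(H)=w_{\ell+1}$. Let $Y_1:=|\mu_1/\mu_0-\hat w_e|$ in Case~1 and $Y_1:=0$ otherwise. Summing over $\pi$ gives
\begin{equation}
\label{eq:Y1}
\E Y_1(G_0)\ \preceq\ \sum_{\ell<R}n^{\ell-2}p^\ell\ \preceq\ n^{-7/4}.
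\end{equation}

\medskip
\noindent\underline{Case 2: $u$ and $v$ have distance at least $R$ in $H$.}\newline
Here $\hat w_e(H)=1$. Let $\Bcal$ be the event that a path of bonds in $\Ocal$ joins $u$ and $v$. Lemma~\ref{lem:reflection}, applied conditionally on $x_u^0$, $x_u^1$ and $x_v$, shows
\begin{equation}
\label{eq:difference}
|\mu_1(H)-\mu_0(H)|\ \leq\ \Prob(G_0=H,\ \Bcal)+\Prob(G_1=H,\ \Bcal).
\end{equation}
Fix $i\in\{0,1\}$. We first discard the event that some path of bonds from $u$ to $v$ in $\Ocal$ is longer than $L$ or not clean. By \eqref{eq:long} and Lemma~\ref{lem:paths}, its probability is $\preceq n^{-10}+\sum_\ell n^{\ell-2}\rho^\ell\preceq n^{-2}$.

On the remaining part of $\{G_i=H\}\cap\Bcal$ there is a clean path of bonds $\pi$, and then $F:=H[W]$ is a subset of $\pi$. Since we are in Case~2, we have $F\neq\pi$ or $\ell\geq R$. We call a pair $(\pi,F)$ with $F\subseteq\pi$ and this property a \emph{profile}. Note that
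\begin{equation}
\label{eq:profiles}
\sum_{(\pi,F)}\rho^{|\pi|}\ \leq\ \sum_{\ell\geq2}n^{\ell-1}(2\rho)^\ell\ \leq\ \frac1n .
\end{equation}

Fix a profile. The graph $F$ is a disjoint union of paths. Given $F\subseteq G$, any further pair is an edge with probability $p$ or $pw_k$ for some $k$, and any two points have a joint density bounded by $1/p$ with respect to $\sigma\otimes\sigma$. So outside an event of conditional probability $\preceq1/n$, we have $G_0[W]=F$ and the points in $W$ are separated. Lemma~\ref{lem:decouple} now gives
\begin{equation}
\label{eq:forest}
\sum_{H:\,H[W]=F}\big|p^{-|F|}\mu_0(H)-\mu^W(H^W)\big|\ \preceq\ \frac1n .
\end{equation}
Let $E$ be the event that $\pi$ is a clean path of bonds and $G_i[W]=F$. Then $\Prob(E)\preceq\rho^\ell$ by Lemma~\ref{lem:paths}. Combining Lemma~\ref{lem:decouple} for $E$ with \eqref{eq:forest}, we obtain
\[
\sum_{H:\,H[W]=F}\big|\Prob(E,\ G_i=H)-\Prob(E)\,p^{-|F|}\mu_0(H)\big|\ \preceq\ \frac{\rho^\ell}n .
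\]
By \eqref{eq:profiles}, these errors add up to $\preceq n^{-2}$. Inserting this into \eqref{eq:difference} proves \eqref{eq:decomposition}, with a function $Y_2\geq0$ and a function $D$ satisfying
\begin{equation}
\label{eq:Y2}
\E Y_2(G_0)\preceq n^{-2},\qquad D(H):=\sum_{(\pi,F)}\rho^{|\pi|}p^{-|F|}\one\{F\subseteq H\}.
\end{equation}

It remains to analyze $D$. Put $\psi(x):=\min(x,x^2)=x\min(1,x)$. Then
\begin{equation}
\label{eq:psiD}
\E\psi(D(G_0))=\sum_{(\pi,F)}\rho^{|\pi|}\,\E\big[\min(1,D(G_0))\,\big|\,F\subseteq G_0\big].
\end{equation}
By \eqref{eq:forest}, the conditional law of $G_0$ given $F\subseteq G_0$ has total variation distance $\preceq1/n$ from the unconditional law of $G_0^W\cup F$. For a second profile $(\pi',F')$, the graph $F'\setminus F$ is a forest. Therefore
\[
\E D(G_0^W\cup F)\ \leq\ \sum_{(\pi',F')}\rho^{|\pi'|}p^{-|F'\cap F|}\ \leq\ \sum_{\pi'}(2\rho)^{|\pi'\setminus F|}\Big(\frac{2\rho}p\Big)^{|\pi'\cap F|}.
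\]
We have $2\rho/p\leq1/(2+c)$. The paths $\pi'\not\subseteq F$ contribute $\preceq1/n$, by Lemma~\ref{lem:overlap} for $J=F\cup\{e\}$ and the cycles $\pi'\cup\{e\}$. The inclusion $\pi'\subseteq F$ forces $\pi'=F=\pi$, hence $\ell\geq R$. This single term is at most $(2+c)^{-R}\preceq n^{-1/4}$. So each conditional expectation in \eqref{eq:psiD} is $\preceq n^{-1/4}$, and \eqref{eq:profiles} yields
\begin{equation}
\label{eq:D}
\E\psi(D(G_0))\ \preceq\ n^{-5/4}.
\end{equation}

\medskip
We now combine the two cases. The function $\psi$ is increasing, and for $x,y\geq0$ and $t\geq1$ we have $\psi(tx+y)\leq4t^2\psi(x)+2y$. Further, $p\leq p\hat w_e\leq1/2$. The chain rule for relative entropy, Lemma~\ref{lem:kl}, \eqref{eq:decomposition}, \eqref{eq:Y1}, \eqref{eq:Y2} and \eqref{eq:D} thus give
\[
\KL(P_d\,\|\,\hat P)=\sum_e\E\kl\big(\Prob(e\in G\,|\,G\cap\Ocal_e),\ p\hat w_e(G)\big)\preceq n^2p\,n^{-5/4}\preceq n^{-1/4}.
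\]
This is \eqref{eq:goal1}.

\subsubsection{Comparison with the planted model.}
Let $\omega$ be any weight sequence. Let $G'$ have law $Q_\omega$, and let $G^*\subseteq G'$ be the Erd\H{o}s--R\'enyi graph from which it is built. Let $J$ be as in Lemma~\ref{lem:overlap}. Conditioning on the planted cycles gives
\[
\Prob(J\subseteq G')\leq p^{|J|}\prod_\gamma\big(1-\theta_\gamma+\theta_\gamma p^{-|\gamma\cap J|}\big),
\]
where from now on $\gamma$ ranges over short cycles. A factor equals one if $\gamma\cap J=\emptyset$, is at most $\omega_{|\gamma|}$ if $\gamma\subseteq J$, and is at most $1+n^\eps p^{|\gamma\setminus J|}$ otherwise. By Lemma~\ref{lem:overlap},
\begin{equation}
\label{eq:plantedsub}
\Prob(J\subseteq G')\ \leq\ \big(1+n^{C\eps-3/4}\big)\,p^{|J|}\prod_{\gamma\subseteq J}\omega_{|\gamma|}.
\end{equation}

Let $\Hcal$ be the set of graphs whose short cycles are pairwise edge-disjoint. A graph outside $\Hcal$ contains two vertices joined by three internally disjoint paths with $m\leq2R$ edges in total. The complete graph has at most $m^2n^{m-1}$ such subgraphs, so \eqref{eq:plantedsub} gives
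\begin{equation}
\label{eq:Hcal}
Q_\omega(\Hcal^c)\ \preceq\ \sum_{m\leq2R}m^2n^{m-1}p^m\ \preceq\ n^{-1/2}.
\end{equation}
For $H\in\Hcal$, summing over the possible sets of planted cycles yields the identity
\begin{equation}
\label{eq:density}
\frac{Q_\omega(H)}{Q(H)}=\prod_{\gamma\subseteq H}(\omega_{|\gamma|}-\theta_\gamma)\prod_{\gamma\not\subseteq H}(1-\theta_\gamma).
\end{equation}

Now let $\omega=w$. Write $\gamma^-$ for the path obtained from $\gamma$ by deleting its last edge in the fixed order, and set
\[
S(H):=\sum_\gamma p\,(w_{|\gamma|}-1)\one\{\gamma^-\subseteq H\},\qquad\Lambda:=\E S(G^*)=\sum_\gamma\theta_\gamma\preceq n^{1/4}.
\]
Only pairs of paths with a common edge contribute to the variance of $S(G^*)$. Lemma~\ref{lem:overlap} with $J=\gamma^-$ therefore gives
\[
\Var S(G^*)\ \leq\ n^\eps\sum_\gamma\theta_\gamma\sum_{\gamma':\,\gamma'\cap\gamma^-\neq\emptyset}p^{|\gamma'\setminus\gamma^-|}\ \preceq\ n^{-1/2}.
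\]
Moreover $S(G')\geq S(G^*)$, and $\E S(G')-\Lambda\preceq n^{-1/2}$ by \eqref{eq:plantedsub}. Hence
\begin{equation}
\label{eq:compensator}
\E|S(G')-\Lambda|\ \preceq\ n^{-1/4}.
\end{equation}

Let $H\in\Hcal$ and $e\in H$. Then $\hat w_e(H)=w_{|\gamma|}$ if $e$ is the last edge of a short cycle $\gamma\subseteq H$, and $\hat w_e(H)=1$ otherwise. Also, the sum of $p(\hat w_e(H)-1)$ over all pairs $e$ is at most $S(H)$, and each of its terms is $\preceq1/n$. It follows that
\[
\frac{\hat P(H)}{Q(H)}=\prod_{e\in H}\hat w_e(H)\prod_{e\notin H}\Big(1-\frac{p(\hat w_e(H)-1)}{1-p}\Big)\ \geq\ \exp\big(-(1+n^{C\eps-1})S(H)\big)\prod_{\gamma\subseteq H}w_{|\gamma|}.
\]
On the other hand, $\sum_{\gamma\subseteq H}\theta_\gamma\leq p^2S(H)$, so the right-hand side of \eqref{eq:density} is at most $\exp(-\Lambda+p^2S(H))\prod_{\gamma\subseteq H}w_{|\gamma|}$. Using $1-\mathrm e^{-x}\leq x$, we conclude
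\[
\TV(\hat P,Q_w)=\E\Big(1-\frac{\hat P(G')}{Q_w(G')}\Big)_+\leq Q_w(\Hcal^c)+\E|S(G')-\Lambda|+n^{C\eps-1}\,\E S(G').
\]
By \eqref{eq:Hcal} and \eqref{eq:compensator} this proves \eqref{eq:goal2}, and with it Theorem~\ref{thm:law}.\qed

\section{Testing and dimension estimation}
\label{sec:testing}
\subsection{Setup and Results}
For a graph $H$, let $N(H):=(N_3(H),\ldots,N_R(H))$, where $N_k(H)$ is the number of cycles of length $k$ in $H$. The mean of $N_k$ in $G(n,p)$ is $m_k:=n(n-1)\cdots(n-k+1)p^k/(2k)$. To a weight sequence $\omega$ we associate the product of Poisson laws
\[
\Pi_\omega:=\bigotimes_{k=3}^R\Poi(m_k\omega_k).
\]

\begin{theorem}
\label{thm:poisson}
Assume \eqref{eq:A1}, and let $\omega,\omega'$ be weight sequences. Then the following holds as $n\to\infty$, uniformly in all parameters.
\begin{enumerate}[i)]
\item The law of $N$ under $Q_\omega$ has total variation distance $o(1)$ from $\Pi_\omega$.
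\item $\TV(Q_\omega,Q_{\omega'})=\TV(\Pi_\omega,\Pi_{\omega'})+o(1)$.
\item With $h(\omega,\omega'):=\sum_{k=3}^Rm_k\big(\sqrt{\omega_k}-\sqrt{\omega'_k}\,\big)^2$, the distance in ii) tends to $0$ resp.\ $1$ if and only if $h(\omega,\omega')$ tends to $0$ resp.\ $\infty$.
\end{enumerate}
If $\omega=w(d)$ and $d$ satisfies \eqref{eq:A2}, then $Q_\omega$ may be replaced by $P_d$ in all statements, and likewise for $\omega'$.
\end{theorem}

The applications need finer information on triangles, which is proved in Appendix~\ref{app:weights}.

\begin{lemma}
\label{lem:triangles}
Assume \eqref{eq:A1} and \eqref{eq:A2}.
\begin{enumerate}[a)]
\item If $L\eta\to0$, or if $c$ is bounded and $L\ll d\leq L^4$, then
\[
\log w_3=(1+o(1))\,\frac{(2\log(1/p))^{3/2}}{\sqrt d}.
\]
\item If $d\leq L^4$, then $C^{-1}\eta^3\leq\log w_3(d)-\log w_3(d+1)\leq C\eta^3$.
\end{enumerate}
\end{lemma}

\subsection{Examples}
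\subsubsection{A threshold for every cycle length.}
Let $w^{<k}$ be obtained from $w$ by replacing $w_j$ with $1$ for all $j\geq k$. So under $Q_{w^{<k}}$, only cycles of length less than $k$ are planted.

\begin{corollary}
\label{cor:cascade}
Assume \eqref{eq:A1} and \eqref{eq:A2}, and fix $k\geq3$. Then
\[
\TV(P_d,Q_{w^{<k}})\ \longrightarrow\ \begin{cases}0&\text{if }d\gg(c\log n)^{k/(k-2)},\\ 1&\text{if }d\ll(c\log n)^{k/(k-2)}.\end{cases}
\]
\end{corollary}
\begin{proof}
Put $x:=L\eta^{k-2}$, so that $c^kx^2=(cL)^k/d^{k-2}$. If this tends to zero, then $x\to0$. Lemma~\ref{lem:weights} then gives $w_j-1\leq2L(C\eta)^{j-2}$ for all $j\geq k$. Since $c(C\eta)^2\leq1/2$,
\[
h(w,w^{<k})\leq\sum_{j\geq k}4c^jL^2(C\eta)^{2(j-2)}\leq8C^{2k}c^kx^2\longrightarrow0 .
\]
Now let $c^kx^2\to\infty$. Then $k\leq R$ eventually. Indeed $R\geq4$, and for $k\geq5$ condition \eqref{eq:A2} forces $c\leq L^2$, so that $R\to\infty$. By Lemma~\ref{lem:weights}, $h(w,w^{<k})\geq C^{-1}m_k\min(x,x^2)$. This tends to infinity, because $m_k\sim c^k/(2k)$ and $c^kx\geq c_0^{k/2}(c^kx^2)^{1/2}$. In both cases Theorem~\ref{thm:poisson} iii) applies.
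\end{proof}

The case $k=3$ is the detection threshold from the introduction. The case $k=4$ says that planted triangles describe the graph down to $d\asymp(c\log n)^2$ and no further. For fixed $c$, all the thresholds $\log^3n$, $\log^2n$, $\log^{5/3}n,\ldots$ lie in the range \eqref{eq:A2}.

\subsubsection{The critical dimension.}
Let $\Phi$ be the standard normal distribution function.

\begin{corollary}
\label{cor:window}
Assume \eqref{eq:A1} and $(2np\log(1/p))^3/d\to\beta^2$, where $\beta\in(0,\infty)$.
\begin{enumerate}[i)]
\item If $c$ is fixed, then
\[
\TV(P_d,Q)\ \longrightarrow\ \TV\Big(\Poi\Big(\frac{c^3}6\Big),\ \Poi\Big(\frac{c^3}6\exp\big(\beta c^{-3/2}\big)\Big)\Big).
\]
\item If $c\to\infty$, then $\TV(P_d,Q)\to2\Phi\big(\beta/(2\sqrt6)\big)-1$.
\end{enumerate}
In both cases, a test based on the number of triangles is asymptotically optimal.
\end{corollary}
\begin{proof}
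We have $d\asymp(cL)^3$, so \eqref{eq:A2} holds and $d\gg(cL)^2$. By Corollary~\ref{cor:cascade} with $k=4$ and Theorem~\ref{thm:poisson},
\[
\TV(P_d,Q)=\TV(\Poi(m_3),\Poi(m_3w_3))+o(1),
\]
and the right-hand side is also the distance between the two laws of $N_3$, up to $o(1)$. Now $m_3\sim c^3/6$, and $\log w_3\sim\beta c^{-3/2}$ by Lemma~\ref{lem:triangles} a). This gives i). In case ii) we have $m_3\to\infty$ and $\sqrt{m_3}\,(w_3-1)\to\beta/\sqrt6$, and the local limit theorem for the Poisson law gives the claim.
\end{proof}

\subsubsection{Recovery of the dimension.}
\begin{corollary}
\label{cor:dimension}
Fix $c>0$ and $\delta\in(0,1)$, let $p=c/n$, and set
\[
d_*:=\frac29\cdot\frac{(\log n)^3}{(\log\log n)^2}.
\]
\begin{enumerate}[i)]
\item There is an estimator $\hat d$, depending on the graph only through $N_3$, such that $P_d(\hat d=d)\to1$ uniformly over $K(1+c)^2\log n\leq d\leq(1-\delta)d_*$.
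\item If $d\geq(1+\delta)d_*$, then $\TV(P_d,P_{d+1})\to0$.
\end{enumerate}
\end{corollary}
\begin{proof}
On the range $K(1+c)^2L\leq d\leq L^4$, Lemma~\ref{lem:triangles} b) shows that $w_3$ is strictly decreasing in $d$ and that
\[
\Big(\sqrt{w_3(d)}-\sqrt{w_3(d+1)}\Big)^2\ \asymp\ g(d):=\eta^6w_3(d).
\]
The function $g$ is decreasing as well. At $d=\lfloor sd_*\rfloor$ with fixed $s>0$ we have $\eta=L^{-1+o(1)}$, and Lemma~\ref{lem:triangles} a) gives $\log w_3\sim6s^{-1/2}\log L$. Thus
\[
g(\lfloor sd_*\rfloor)=L^{6/\sqrt s-6+o(1)}.
\]

For i), it follows that the gaps between the numbers $\sqrt{m_3w_3(d)}$ tend to infinity uniformly over the stated range. Let $\hat d$ be a dimension in this range for which that number is closest to $\sqrt{N_3}$. If $X$ has law $\Poi(\lambda)$, then $\E(\sqrt X-\sqrt\lambda)^2\leq\E(X-\lambda)^2/\lambda=1$. So the claim follows from Theorem~\ref{thm:poisson} i).

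For ii), we have $d\gg L^2$. As in the proof of Corollary~\ref{cor:cascade}, the terms with $k\geq4$ contribute $o(1)$ to $h(w(d),w(d+1))$. The term $k=3$ also tends to zero: for $d\leq L^4$ because $g(d)\to0$, and for $d>L^4$ because $w_3\to1$ by Lemma~\ref{lem:weights}. Now apply Theorem~\ref{thm:poisson} iii).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:poisson}}
We use the following form of \cite[Theorem~2]{AGG}. Let $(I_\alpha)_\alpha$ be finitely many indicators, and let $B_\alpha\ni\alpha$ be index sets such that $I_\alpha$ is independent of $(I_{\alpha'})_{\alpha'\notin B_\alpha}$. Then the total variation distance between $(I_\alpha)_\alpha$ and independent Poisson variables with the same means is at most
\[
4\sum_\alpha\sum_{\alpha'\in B_\alpha}\E I_\alpha\,\E I_{\alpha'}+4\sum_\alpha\sum_{\alpha'\in B_\alpha\setminus\{\alpha\}}\E I_\alpha I_{\alpha'} .
\]

For i), we attach two indicators to each short cycle $\gamma$. The first is $\one\{\gamma\subseteq G^*\}$, and its index set consists of the indicators of this kind whose cycles share an edge with $\gamma$. The second records whether $\gamma$ is planted, and is independent of all others. By Lemma~\ref{lem:overlap} with $J=\gamma$, the bound above is at most
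\[
4\sum_\gamma\big(p^{2|\gamma|}+\theta_\gamma^2\big)+8\sum_\gamma p^{|\gamma|}\sum_{\substack{\gamma'\neq\gamma\\ \gamma'\cap\gamma\neq\emptyset}}p^{|\gamma'\setminus\gamma|}\ \preceq\ n^{-1/2}.
\]
If $G'\in\Hcal$, then a short cycle of $G'$ is either planted, or shares no edge with a planted cycle and hence lies in $G^*$. The probability that some planted cycle also lies in $G^*$ is at most $p^3\sum_\gamma\theta_\gamma=o(1)$. So by \eqref{eq:Hcal}, with probability $1-o(1)$, every $N_k(G')$ is the sum of the indicators attached to cycles of length $k$. These sums have means $m_k\omega_k$, which proves i).

For ii), note that by \eqref{eq:density}, the ratio $Q_\omega(H)/Q_{\omega'}(H)$ is a function of $N(H)$ for $H\in\Hcal$. Hence $\TV(Q_\omega,Q_{\omega'})$ exceeds the distance between the two laws of $N$ by at most $Q_\omega(\Hcal^c)+Q_{\omega'}(\Hcal^c)$, and it is never smaller than that distance. Now use \eqref{eq:Hcal} and i).

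For iii), write $h:=h(\omega,\omega')$. The Hellinger affinity of $\Pi_\omega$ and $\Pi_{\omega'}$ equals $\mathrm e^{-h/2}$, so
\[
1-\mathrm e^{-h/2}\leq\TV(\Pi_\omega,\Pi_{\omega'})\leq\sqrt{1-\mathrm e^{-h}}.
\]
The last statement of the theorem follows from Theorem~\ref{thm:law}.\qed

\appendix
\section{Proof of Lemmas~\ref{lem:weights} and~\ref{lem:triangles}}
\label{app:weights}
We use the notation and results of Lemma~\ref{lem:caps}.

\begin{proof}[Proof of Lemma~\ref{lem:weights}]
We recall some standard facts on spherical harmonics, see \cite[Chapter~2]{AH}. Let $g_j$ be the orthogonal polynomial of degree $j$ for the density $f_d$, normalized by $g_j(1)=1$. By the Funk--Hecke formula, the operator on $L^2(\sigma)$ with kernel $a/p$ has the eigenvalues $\lambda_j=\E[g_j(U)\,|\,U\geq\tau]$. Their multiplicities satisfy $M_0=1$, $M_1=d$ and $M_j\leq\binom{d+j-1}j$. Thus
\[
w_k=\sum_{j\geq0}M_j\lambda_j^k\qquad\text{and}\qquad\sum_{j\geq0}M_j\lambda_j^2=\frac1p .
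\]
Further, $g_j(u)=\E(u+\mathrm i\sqrt{1-u^2}\,Z)^j$, where $Z$ is a coordinate of a uniform point on $S^{d-2}$. The expression in parentheses has modulus at most $\min(1,|u|+|Z|)$.

Put $j_0:=\lfloor L/4\rfloor$. Lemma~\ref{lem:caps} b) and the subgaussian bound $\E|Z|^j\leq(C\eta)^j$ for $j\leq L$ give $|\lambda_j|\leq(C\eta)^{\min(j,j_0)}$. As $K$ is large, it follows that
\begin{equation}
\label{eq:spectral}
\sum_{j>j_0}M_j|\lambda_j|^k\leq\frac{(C\eta)^{j_0(k-2)}}p\leq\eta^{k-2},\qquad M_j|\lambda_j|^k\leq\frac{(2d(C\eta)^k)^j}{j!}\quad(j\leq j_0).
\end{equation}
Since $d\eta^k=L\eta^{k-2}$, this proves the upper bounds after enlarging $C$.

For the lower bound, recall that the zeros of $g_j$ are the eigenvalues of the $j\times j$ Jacobi matrix of $f_d$. This matrix has zero diagonal, and the squares of its off-diagonal entries are
\[
\frac{i(i+d-3)}{(2i+d-2)(2i+d-4)}\leq\frac id,\qquad 1\leq i<j .
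\]
For $j\leq j_0$ all zeros are therefore at most $2\sqrt{j/d}\leq\eta\leq\tau$, so $\lambda_j\geq0$. Since $\lambda_1\geq\tau\geq\eta$, we obtain $w_k\geq1+d\eta^k-\eta^{k-2}\geq1+\frac12L\eta^{k-2}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:triangles}]
If $L\eta\to0$, then \eqref{eq:spectral} gives $w_3-1=d\lambda_1^3+O(L^2\eta^2+\eta)\sim d\tau^3$. With Lemma~\ref{lem:caps} a), this proves the first case of a).

Now let $d\leq L^4$. The inner products of three independent uniform points can be written as $U_1$, $U_2$ and $U_1U_2+\sqrt{(1-U_1^2)(1-U_2^2)}\,Z$, where $U_1,U_2,Z$ are independent with densities $f_d,f_d,f_{d-1}$. Put $\Delta(u):=1-u_1^2-u_2^2-u_3^2+2u_1u_2u_3$. Their joint density is then $\mathrm e^{\Psi_d(u)}\prod_if_d(u_i)$, where $\Psi_d:=-\infty$ if $\Delta\leq0$, and otherwise
\[
\Psi_d(u):=\log\frac{\alpha_{d-1}}{\alpha_d}-\frac12\log\Delta(u)+\frac{d-3}2\,\Xi(u),\qquad\Xi(u):=\log\frac{\Delta(u)}{\prod_i(1-u_i^2)} .
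\]
Near zero, $\Xi$ is analytic and $\Xi(u)=2u_1u_2u_3+O(|u|^4)$. By Stirling's series, $\log(\alpha_{d-1}/\alpha_d)$ is $O(1/d)$, and its derivative in $d$ is $O(1/d^2)$. Passing to quantiles, we obtain
\[
w_3(d)=\int_{(0,1)^3}\exp\Psi_d\big(\tau_d(pt_1),\tau_d(pt_2),\tau_d(pt_3)\big)\de t .
\]

The part of the integral with $t_1<n^{-\sqrt\eps}$ equals $p^{-3}$ times the probability of a triangle with $U_1>\tau_d(pn^{-\sqrt\eps})$. By Lemma~\ref{lem:caps} c) and d), it is $\preceq n^{-\sqrt\eps}$. By symmetry, restricting the integral to $\min_it_i\geq n^{-\sqrt\eps}$ changes it by at most $n^{-\eps}$. This is negligible, since $w_3\geq1$ and $\eta^3\geq L^{-5}$.

On the restricted domain, Lemma~\ref{lem:caps} a) gives $u_i:=\tau_d(pt_i)=\tau(1+O(\sqrt\eps))$ and $\partial_du_i=-\frac\tau{2d}(1+O(\sqrt\eps))$. Consequently
\[
\Psi_d(u)=d\tau^3\big(1+O(\sqrt\eps)\big).
\]
If $c$ is bounded and $d\gg L$, then \eqref{eq:A1} and \eqref{eq:A2} hold eventually for every choice of the constants. So $\eps$ may be taken arbitrarily small here, which proves the second case of a).

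For b), we regard $d$ as a real variable and keep $t$ fixed. The total derivative of $\Psi_d(u)$ with respect to $d$ is
\[
O\Big(\frac1{d^2}+\frac{\eta^2}d\Big)+\frac12\,\Xi(u)+\frac{d-3}2\sum_{i=1}^3\partial_i\Xi(u)\,\partial_du_i=\tau^3\Big(1-\frac32+O(\sqrt\eps)\Big).
\]
It lies between $-C\eta^3$ and $-C^{-1}\eta^3$. Integrating from $d$ to $d+1$ proves b).
\end{proof}

\section{Auxiliary Lemmata}
The inner product $U$ of a uniform point with a fixed unit vector has the density
\[
f_d(u):=\alpha_d(1-u^2)^{(d-3)/2},\qquad\alpha_d:=\frac{\Gamma(d/2)}{\sqrt\pi\,\Gamma((d-1)/2)}\asymp\sqrt d .
\]
It satisfies the standard bound $\Prob(U\geq u)\leq\mathrm e^{-du^2/2}$ for $u\geq0$. We write $T_d(u):=\int_u^1f_d$ and define $\tau_d(q)$ by $T_d(\tau_d(q))=q$, so that $\tau=\tau_d(p)$. These definitions and part a) below also apply to real $d$.

\begin{lemma}
\label{lem:caps}
Assume \eqref{eq:A1} and \eqref{eq:A2}.
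\begin{enumerate}[a)]
\item Let $n^{-2}\leq q\leq n^{-1/2}$ and $u:=\tau_d(q)$. Then $u\leq2\eta$, and up to factors $1+O(\eta^2)+o(1)$,
\[
du^2=2\log\frac1q,\qquad f_d(u)=q\,d\,u,\qquad\E[U\,|\,U\geq u]=u,\qquad\partial_d\tau_d(q)=-\frac u{2d}.
\]
In particular, $\eta\leq\tau\leq2\eta$, $f_d(\tau)\leq Cp\sqrt{dL}$ and $d\tau^2\geq2(1-2\eps)L$.
\item $\E[U^j\,|\,U\geq\tau]\leq(C\eta)^j$ for $1\leq j\leq L$.
\item $\Prob(|U|>\eps)\leq n^{-50}$.
\item If $z_1,\ldots,z_m$ are separated and $m\leq3$, then a uniform point is adjacent to all of them with probability $\preceq n^{-m}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $0<u<1$ let $M(u):=(1-u^2)f_d(u)/((d-1)u)$. Then $uM(u)=\int_u^1tf_d(t)\de t$ and $-M'(u)=f_d(u)\big(1+\frac{1-u^2}{(d-1)u^2}\big)$. Hence
\[
T_d(u)\leq M(u)\leq T_d(u)\Big(1+\frac1{(d-1)u^2}\Big).
\]
This shows that $T_d(d^{-1/2})$ is bounded below, that $T_d(2\eta)\leq n^{-2}$, and that between these two points
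\[
\log T_d(u)=-\tfrac12du^2\big(1+O(\eta^2)\big)+O(\log L).
\]
The first three formulas in a) follow. For the fourth, differentiation under the integral and integration by parts give
\[
\partial_d\log T_d(u)=\partial_d\log\alpha_d+\frac12\log(1-u^2)-\frac1{T_d(u)}\int_u^1\frac{t\,T_d(t)}{1-t^2}\de t=\frac12\log(1-u^2)+O\Big(\frac1d\Big),
\]
where we used $T_d\leq M$. Dividing by $f_d(u)/T_d(u)$ yields $\partial_d\tau_d(q)$.

For b), Jensen's inequality gives $\E[U^j\,|\,U\geq\tau]^{1/j}\leq(p^{-1}\E|U|^L)^{1/L}\leq C\eta$. Part c) holds because $d\geq KL$ with $K$ large in terms of $\eps$. For d), a common neighbor $y$ satisfies $\ip y{z_1+\ldots+z_m}\geq m\tau$, and $|z_1+\ldots+z_m|^2\leq m(1+2\eps)$. This has probability at most $\exp(-md\tau^2/(2+4\eps))\preceq n^{-m}$.
\end{proof}

\begin{lemma}
\label{lem:kl}
Let $\kl(s,t)$ be the relative entropy of the Bernoulli law with mean $s$ with respect to the one with mean $t$. If $p\leq1/3$, $s\in[0,1]$ and $t\in[p,1/2]$, then
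\[
\kl(s,t)\leq2p\log(1/p)\,\psi\big(|s-t|/p\big),\qquad\text{where }\psi(x)=\min(x,x^2).
\]
\end{lemma}
\begin{proof}
Comparison with the $\chi^2$-divergence gives $\kl(s,t)\leq(s-t)^2/(t(1-t))\leq2(s-t)^2/p$. Further, $\kl(\cdot,t)$ is convex and vanishes at $t$, with $\kl(0,t)\leq2t$ and $\kl(1,t)\leq\log(1/p)$. Hence also $\kl(s,t)\leq2\log(1/p)\,|s-t|$.
\end{proof}

\end{document}
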